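# Iterative proportional fitting converges whenever the entropy problem is finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture, going back to Ireland and Kullback, that iterative proportional fitting converges on general spaces. For any number of possibly overlapping marginals, the iterates converge in relative entropy to the information projection as soon as one feasible measure has finite entropy. For the multi-marginal Sinkhorn algorithm we obtain a rate for every integrable cost. It is $O(1/t)$ for square-integrable costs, and this exponent is sharp. In contrast, we show that alternating information projections onto two general linear families can converge to the wrong measure.

## 1. Introduction

Let $(\Omega,\mathcal F,R)$ be any probability space. Let $\mathcal F_1,\dots,\mathcal F_N$ be sub-$\sigma$-algebras and let $\mu_i$ be a probability measure on $\mathcal F_i$. Writing $D$ for relative entropy, put
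$$
\mathcal Q=\{P:\ P|_{\mathcal F_i}=\mu_i\text{ for all }i\},\qquad I=\inf_{P\in\mathcal Q}D(P\|R)\in[0,\infty].
$$
This covers entropic optimal transport, Schrödinger bridges with several prescribed times, continuous contingency tables with overlapping margins, and push-forward constraints.

Given a schedule of indices $i(1),i(2),\dots$, the *iterative proportional fitting procedure* (IPFP, or Sinkhorn's algorithm) is
$$
P_0=R,\qquad P_n=e^{d_n}P_{n-1},\qquad e^{d_n}=\frac{d\mu_{i(n)}}{d(P_{n-1}|_{\mathcal F_{i(n)}})}.
$$
Set $\delta_n=D(P_n\|P_{n-1})=\int d_n\,d\mu_{i(n)}$, with $\delta_n=\infty$ if the step is undefined. The conjecture is that, in cyclic order, $P_n$ converges to the minimizer $P^*$ whenever $I<\infty$. It originates in the 1968 papers of Ireland and Kullback [IK, K]; see Rüschendorf [R].

### Previous results

* Csiszár [Cs] proved convergence for finite $\Omega$, for arbitrary linear constraints.
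* For two marginals, Rüschendorf [R] proved convergence under conditions that exclude quadratic cost with unbounded supports. Nutz and Wiesel [NW] proved convergence in total variation for continuous costs with an exponential moment. Weak convergence for more general continuous costs is in [N].
* Ghosal and Nutz [GN] proved the rate $O(1/t)$ for two marginals when the dual iterates have uniform exponential moments, for example for quadratic cost with subgaussian marginals. Exponential rates are known under further structure, e.g. [CDG].
* For multi-marginal transport with bounded cost, Di Marino and Gerolin [DG] proved convergence and Carlier [Ca] an exponential rate.
* For general constraints, the convergence theorems assume bounds on the iterates themselves. Bhattacharya [B] and Shi and Estep [SE] assume boundedness and uniform integrability conditions, which [SE] verify under weak dependence. Eckstein and Lakhal [EL] obtain an exponential rate for general linear constraints, assuming uniformly bounded log-densities and a closed sum of the constraint spaces.

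### Results

Call a schedule *admissible* if every index occurs and the times can be cut into consecutive blocks $B_1,B_2,\dots$ ("sweeps") such that $|B_t|=O(\log(t+1))$ and each sweep visits every index visited earlier. The cyclic order is admissible. So, almost surely, is an i.i.d. uniform order, by Borel–Cantelli. In the first theorem, countably many marginals are also allowed.

**Theorem 1.** *For every admissible schedule, $\sum_{n\ge1}\delta_n=I$ in $[0,\infty]$. If $I<\infty$, there is a unique minimizer $P^*$, and*
$$
D(P^*\|P_n)=\sum_{k>n}\delta_k\longrightarrow0 .
$$
*In particular $P_n\to P^*$ in total variation.*

No topology, product structure, positivity or existence of dual potentials is assumed. Finite entropy cannot be weakened to absolute continuity (Proposition 7).

The remaining theorems use the cyclic order. We write $E_t=D(P^*\|P_{tN})$ for the error after $t$ sweeps.

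**Theorem 2.** *Let $\Omega=X_1\times\dots\times X_N$ with the coordinate $\sigma$-algebras. Let $\lambda=\mu_1\otimes\dots\otimes\mu_N$ and $R=e^{-c}\lambda$ with $c\in L^1(\lambda)$. Let $c_i(x_i)$ be the integral of $c$ over the other variables, and $\gamma_i=1+c_i^+$. There is a constant $C_N$, depending only on $N$, such that for all $t\ge1$*
$$
E_t\le C_N\,\omega(t),\qquad \omega(t):=\sum_{i=1}^N\int\min\Big(\gamma_i,\frac{\gamma_i^2}{t}\Big)\,d\mu_i .
$$
*In particular, if $c\in L^p(\lambda)$ with $1<p\le2$, then $E_t=O(t^{1-p})$. For each such $p$ the exponent is optimal, already for $N=2$.*

For quadratic cost, the $O(1/t)$ bound of [GN] on $D(P^*\|P_n)$ therefore needs only fourth moments, and it holds for any number of marginals.

**Theorem 3.** *Let the $\mathcal F_i$ be arbitrary and $I<\infty$. Let $g_i\in L^1(\mu_i)$ be $\mathcal F_i$-measurable with $\int e^{g_1+\dots+g_N}dR\le1$. Put $J=\sum_i\int g_i\,d\mu_i$, and suppose $G=\sum_i\|g_i^+\|_{L^2(\mu_i)}<\infty$. Then, with $\alpha=1/(9N+2)$,*
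$$
E_t\le (I-J)+I^{1-\alpha}\Big(\frac{9N(N+G)^2}{t}\Big)^{\alpha}.
$$
*In particular $E_t=O(t^{-\alpha})$ whenever $P^*=e^{\sum g_i}R$ with $g_i\in L^2(\mu_i)$.*

We do not claim that $\alpha$ is optimal.

Csiszár's finite theorem and von Neumann's alternating projection theorem suggest that Theorem 1 should hold for all linear constraints. It does not.

**Theorem 4.** *On a countable set there are probability measures $W,R$ with $\log(dR/dW)$ bounded, and linear spaces $H_1,H_2$ of bounded functions, with the following properties. Let $\mathcal Q_i=\{P:\int h\,dP=\int h\,dW\text{ for all }h\in H_i\}$.*

1. *The alternating information projections $P_n$ of $R$ onto $\mathcal Q_1,\mathcal Q_2$ satisfy $\log(dP_n/dP_{n-1})\in H_{i(n)}$. In particular, the Pythagorean identity holds at every step.*
2. *$P_n\to W\in\mathcal Q_1\cap\mathcal Q_2$ in total variation.*
3. *$W$ does not minimize $D(\cdot\|R)$ on $\mathcal Q_1\cap\mathcal Q_2$.*
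4. *$\overline H_1+\overline H_2$ is closed in $L^2(W)$.*

So the boundedness hypothesis of [EL] cannot be dropped, even if no rate is asked for. Our method does, however, allow one martingale-type constraint.

**Theorem 5.** *Let $Z:\Omega\to\mathbb R^d$ be bounded and measurable. Strengthen the first constraint to $P|_{\mathcal F_1}=\mu_1$ and $\mathbb E_P[Z|\mathcal F_1]=0$. Suppose some feasible $\bar P$ has $D(\bar P\|R)<\infty$ and $\mathbb E_{\bar P}[ZZ^\top|\mathcal F_1]\ge\kappa\,\mathrm{Id}$ for a constant $\kappa>0$. Then the cyclic information projections $P_n$ and the minimizer $P^*$ exist, and $D(P^*\|P_n)\to0$.*

With $Z=y-x$ this is the martingale Sinkhorn algorithm with a merely measurable cost. For regular costs, exponential rates are known [CCRW].

**The idea.** Earlier compactness proofs bound the entropy of $P_n$, which requires uniform control of the potentials. We bound instead the entropy of the *pointwise minimum of the iterates in one sweep*. Every marginal of this sub-probability measure lies below its target. As a result only the negative parts of the increments $d_k$ matter, and their squared $L^2$ norms are automatically summable. We finish with a subsequence argument of the kind Jones [J] used for projection pursuit.

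## 2. The lower envelope and the proof of Theorem 1

For an $\mathcal F_i$-measurable function, $\|\cdot\|_2$ is the norm in $L^2(\mu_i)$. Write
$$
p_n=\frac{dP_n}{dR},\qquad \varphi_n^i=\sum_{k\le n,\ i(k)=i}d_k,\qquad S_n=\sum_{k\le n}\delta_k,\qquad S=\lim_n S_n .
$$
Thus $\log p_n=\sum_i\varphi_n^i$ and $\sum_i\int\varphi^i_n\,d\mu_i=S_n$.

We first recall the Pythagorean identity [Cs]. Let $P\in\mathcal Q$ with $D(P\|P_{k-1})<\infty$. By data processing, step $k$ is defined and $\delta_k<\infty$. So $d_k\in L^1(P)$ with integral $\delta_k$, and $D(P\|P_k)=D(P\|P_{k-1})-\delta_k$. By induction,
$$
D(P\|P_n)=D(P\|R)-S_n\qquad\text{if }P\in\mathcal Q\text{ and }D(P\|R)<\infty. \tag{1}
$$
Hence $S\le I$. It remains to prove $I\le S$, so assume $S<\infty$.

Let $\chi(x)=e^{-x}-1+x\ge (x^-)^2/2$. Since $\int e^{-d_k}d\mu_{i(k)}=P_{k-1}(d_k>-\infty)\le1$, we have
$$
\int\chi(d_k)\,d\mu_{i(k)}\le\delta_k,\qquad \|d_k^-\|_2\le\sqrt{2\delta_k}. \tag{2}
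$$

For the $t$-th sweep define
$$
\Delta_t=\sum_{k\in B_t}\delta_k,\qquad a_t=\sum_{k\in B_t}\sqrt{\delta_k},\qquad A_t=a_1+\dots+a_t,
$$
and the lower envelope
$$
m_t=\min_{k\in B_t}p_k,\qquad M_t=m_tR .
$$

**Lemma 6.** *Let $n=\max B_t$. For each index $i$ visited in $B_t$ we have $M_t|_{\mathcal F_i}=\rho_i\mu_i$, where*
$$
0\le\rho_i\le1,\qquad\|1-\rho_i\|_2\le2a_t. \tag{3}
$$
*Moreover,*
$$
\int m_t\log m_t\,dR\le S_n+\sum_i\int(\varphi_n^i)^-(1-\rho_i)\,d\mu_i\le S_n+2\sqrt2\,a_tA_t. \tag{4}
$$

*Proof.* Choose $k\in B_t$ with $i(k)=i$. Then $M_t\le P_k$ and $P_k|_{\mathcal F_i}=\mu_i$, so $\rho_i$ exists and lies in $[0,1]$. Pointwise,
$$
0\le\sqrt{p_k}-\sqrt{m_t}\le\sum_{l\in B_t}\big|\sqrt{p_l}-\sqrt{p_{l-1}}\big| .
$$
Squared Hellinger distance is at most relative entropy, so $\|\sqrt{p_k}-\sqrt{m_t}\|_{L^2(R)}\le a_t$. By the conditional Cauchy–Schwarz inequality, the Hellinger distance of finite measures does not increase under restriction to $\mathcal F_i$. Thus $\|1-\sqrt{\rho_i}\|_2\le a_t$. Since $1-\rho_i\le2(1-\sqrt{\rho_i})$, we get (3).

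Every index used up to time $n$ is visited in $B_t$. Each $\varphi_n^i$ therefore lies in $L^1(\mu_i)\subset L^1(M_t)$. Since $m_t\le p_n$,
$$
\int m_t\log m_t\,dR\le\int\log p_n\,dM_t=\sum_i\int\varphi_n^i\rho_i\,d\mu_i=S_n-\sum_i\int\varphi_n^i(1-\rho_i)\,d\mu_i .
$$
As $1-\rho_i\ge0$, this gives the first inequality in (4). By (2), $\sum_i\|(\varphi_n^i)^-\|_2\le\sqrt2A_t$. Cauchy–Schwarz and (3) give the second. ∎

*Proof of Theorem 1.* We claim that
$$
\liminf_{t\to\infty}a_tA_t=0. \tag{5}
$$
Choose $C$ with $|B_t|\le L_t:=C\log(t+1)$. Then $a_s\le\sqrt{L_t\Delta_s}$ for $s\le t$, and Hardy's inequality gives
$$
\sum_t\frac{A_t^2}{t^2L_t}\le\sum_t\Big(\frac1t\sum_{s\le t}\sqrt{\Delta_s}\Big)^2\le4S .
$$
If (5) failed, then $A_t^2-A_{t-1}^2\ge a_tA_t$ would force $A_t^2$ to grow at least linearly. The series on the left would then diverge. This proves (5).

Take a subsequence along which $a_tA_t\to0$. Along it $a_t\to0$, because $a_t\le A_t$, and $\limsup\int m_t\log m_t\,dR\le S$ by (4). These $m_t$ are thus uniformly integrable. By the Dunford–Pettis theorem a further subsequence converges weakly in $L^1(R)$ to some $p$. By (3), $pR\in\mathcal Q$.

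The functional $m\mapsto\int m\log m\,dR$ is convex, and lower semicontinuous by Fatou's lemma. It is therefore weakly lower semicontinuous, so
$$
I\le D(pR\|R)\le S\le I .
$$
Hence $S=I$ and a minimizer exists. By (1), every minimizer $P^*$ satisfies $D(P^*\|P_n)=S-S_n\to0$ along the full sequence. Pinsker's inequality gives convergence in total variation, and with it uniqueness. ∎

For the rates we need a quantitative form of the last step. From now on the order is cyclic, so that $a_t^2\le N\Delta_t$ and $\Delta_t=E_{t-1}-E_t$.

Let $g=\sum_i g_i$ with $g_i\in L^1(\mu_i)$ and $\int e^g\,dR\le1$, and put $J=\sum_i\int g_i\,d\mu_i$. Young's inequality reads $m\log m\ge mg+m-e^g$. Applied to $m=dP^*/dR$, it gives $J\le I$. Applied to $m=m_t$ and combined with (4), it gives
$$
J-S_{tN}\le\sum_i\int\big(1+g_i^++(\varphi^i_{tN})^-\big)(1-\rho_i)\,d\mu_i. \tag{6}
$$

## 3. Proof of Theorem 2

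The function $\omega$ is nonincreasing, $t\omega(t)$ is nondecreasing, and $\omega(1)\ge1$. Since $\lambda\in\mathcal Q$, we have $E_0=I\le\int c\,d\lambda\le\omega(1)$.

**Step 1: the potentials are bounded above.** This step is standard (see [N]). Each $\int\varphi_k^j\,d\mu_j$ is a sum of $\delta_l$'s, so it is nonnegative. If $i(k)=i$, Jensen's inequality gives, $\mu_i$-a.e.,
$$
1=\int e^{\sum_j\varphi_k^j-c}\prod_{j\ne i}d\mu_j\ge e^{\varphi_k^i-c_i}.
$$
So $\varphi_k^i\le c_i$ for all $i$ and all $k\ge N$. Use (6) with $g_i=\varphi_k^i$ and let $k\to\infty$. Since $J=S_k\to I$, writing $\varphi^i=\varphi^i_{tN}$ we obtain
$$
E_t\le\sum_i\int\big(\gamma_i+(\varphi^i)^-\big)(1-\rho_i)\,d\mu_i. \tag{7}
$$

**Step 2: lower tails.** We claim that for each $\eta>0$ there is $C=C(N,\eta)$ such that, for all measurable $A$ and $0\le k-l\le N$,
$$
P_k(A)\le C\,P_l(A)+\eta(\delta_{l+1}+\dots+\delta_k). \tag{8}
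$$
Put $r=1+1/\eta$. Since $\chi(x)\ge(x-1)^+$, (2) gives $P_k(d_k>r)\le\eta\delta_k$. Hence $P_k(A)\le e^rP_{k-1}(A)+\eta\delta_k$. Now (8) follows by induction on $k-l$, using the induction hypothesis with $\eta e^{-r}$ in place of $\eta$.

Let $t\ge2$, $\bar\Delta_t=\Delta_{t-1}+\Delta_t$ and $k=(t-1)N+i$. Then $\varphi^i=\varphi^i_k$, and the $i$-th marginal of $P_k$ is $\mu_i$. Let $y>0$. By Step 1, on the event $\{\varphi^i<-Ny\}$ either $\log p_k<-y$, or $\gamma_j>y$ for some $j\ne i$. The first alternative has $P_k$-probability at most $e^{-y}$. For the second, apply (8) with $\eta/N$, taking $l$ to be the last time before $k$ at which marginal $j$ was fitted. This gives
$$
\mu_i(\varphi^i<-Ny)\le e^{-y}+C\sum_j\mu_j(\gamma_j>y)+\eta\bar\Delta_t .
$$
Let $L\ge1$, $K=2Lt$ and $f_i=\min((\varphi^i)^-,K)$. Integrating the tail bound,
$$
\|f_i\|_2^2\le2N^2+C\sum_j\int\min(N\gamma_j,K)^2d\mu_j+\eta K^2\bar\Delta_t\le C\,t\omega(t)+4\eta L^2t^2\bar\Delta_t. \tag{9}
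$$
Here we used $\min(\gamma,t)^2\le t\min(\gamma,\gamma^2/t)$. From now on $C$ denotes constants depending only on $N,L,\eta$.

**Step 3: the part below $-K$.** Put $\theta_s=L\sqrt{t/s}$, so that $\sum_{s\le t}\theta_s\le K$. Then
$$
\big((\varphi^i)^--K\big)^+\le\sum_{s\le t}\big(d^-_{(s-1)N+i}-\theta_s\big)^+ .
$$
For $x\ge0$ we have $(x-\theta)^+\le x^5/\theta^4\le120\,\theta^{-4}\chi(-x)$. So by (2),
$$
\sum_i\int\big((\varphi^i)^--K\big)^+d\mu_i\le\frac{120}{L^4t^2}\sum_{s\le t}s^2\Delta_s. \tag{10}
$$

**Step 4: a recursion.** In (7), split
$$
\gamma_i+(\varphi^i)^-=\big[\gamma_i1_{\{\gamma_i\le t\}}+f_i\big]+\big[\gamma_i1_{\{\gamma_i>t\}}+((\varphi^i)^--K)^+\big].
$$
For the first bracket use Cauchy–Schwarz, (9), and $\|1-\rho_i\|_2\le2(N\bar\Delta_t)^{1/2}$. For the second use $1-\rho_i\le1$ and (10). The result is
$$
E_t\le C\big(t\bar\Delta_t\,\omega(t)\big)^{1/2}+4N^{3/2}L\sqrt\eta\;t\bar\Delta_t+\omega(t)+\frac{120}{L^4t^2}\sum_{s\le t}s^2\Delta_s .
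$$
Let $\varepsilon=1/44$. Choose $L$ with $120L^{-4}\le\varepsilon$, and then $\eta$ with $4N^{3/2}L\sqrt\eta\le\varepsilon/2$. The AM–GM inequality gives a constant $C_0=C_0(N)$ such that
$$
E_t\le C_0\,\omega(t)+\varepsilon\,t\bar\Delta_t+\frac{\varepsilon}{t^2}\sum_{s\le t}s^2\Delta_s\qquad(t\ge2). \tag{11}
$$

**Step 5: solving the recursion.** It suffices to bound the record values of $E_T/\omega(T)$. For $T\le5$ we have $E_T\le\omega(1)\le5\omega(T)$. So let $T\ge6$ and suppose
$$
\Lambda:=\frac{E_T}{\omega(T)}=\max_{1\le s\le T}\frac{E_s}{\omega(s)}\ge1 .
$$
Put $u=\lfloor T/2\rfloor$, so that $u-1\ge T/4$. Since $\sum_{u<t\le T}\bar\Delta_t\le2E_{u-1}$, some $t\in(T/2,T]$ satisfies
$$
t\bar\Delta_t\le4E_{u-1}\le4\Lambda\,\omega(u-1)\le16\Lambda\,\omega(T).
$$
Summation by parts, with $E_0\le t\omega(t)$ and $sE_s\le\Lambda t\omega(t)$ for $1\le s\le t$, gives
$$
\frac1{t^2}\sum_{s\le t}s^2\Delta_s\le\frac1{t^2}\sum_{s=0}^{t-1}(2s+1)E_s\le3\Lambda\,\omega(t)\le6\Lambda\,\omega(T).
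$$
Since $E_T\le E_t$, (11) yields $\Lambda\le2C_0+22\varepsilon\Lambda$, that is, $\Lambda\le4C_0$. This proves $E_t\le C_N\omega(t)$. The $L^p$ bound follows from $\min(\gamma,\gamma^2/t)\le\gamma^pt^{1-p}$.

**Step 6: optimality.** Fix $p\in(1,2]$ and a probability vector $w_j\propto2^{-pj}j^{-2}$, $j\ge1$. On $X=\{1,2,\dots\}\times\{0,1\}$ let $\mu_1=\mu_2=\mu$, with $\mu(j,0)=w_j/3$ and $\mu(j,1)=2w_j/3$. Give the cell $((j,a),(k,b))$ the weight
$$
\begin{cases}w_j/3,&\text{if }j=k\text{ and }(a,b)\ne(1,1),\\ \mu(j,a)\,\mu(k,b)\,e^{-2^j-2^k},&\text{otherwise.}\end{cases}
$$
The total weight lies in $[1,2]$. Normalize it to obtain $R$. Then $|c|=O(2^j+2^k)$, so $c\in L^p(\lambda)$.

Both marginals of $R$ are within a factor $4$ of $\mu$, so $|d_1|,|d_2|\le\log16$. For $k\ge3$, the measure $P_{k-2}$ already has the marginal that is fitted at step $k$, so $\|d_k\|_\infty\le\|d_{k-1}\|_\infty$. Hence $P_n\le16^nR$.

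Let $F_j=\{(j,1)\}\times(X\setminus\{(j,0)\})$. Every coupling gives $F_j$ mass at least $w_j/3$, whereas $P_n(F_j)\le16^nw_je^{-2^j}$. Choose $j$ with $6n\le2^j<12n$. By data processing,
$$
D(P^*\|P_n)\ge P^*(F_j)\Big(\log\frac{P^*(F_j)}{P_n(F_j)}-1\Big)\ge\frac{nw_j}{3}\ge\mathrm{const}\cdot\frac{n^{1-p}}{\log^2(n+1)} .
$$
This completes the proof. ∎

## 4. Proof of Theorem 3

The recursion below is in the spirit of DeVore and Temlyakov's analysis of the greedy algorithm [DT].

Put $x_t=J-S_{tN}$ and $b_t=N+G+A_t$, with $A_0=0$. Then $E_t=I-J+x_t$. By (6), (3) and (4),
$$
x_t\le3a_tb_t,\qquad\text{while}\qquad a_t^2\le N(x_{t-1}-x_t). \tag{12}
$$
Fix $T$. We may assume $x_T>0$, so that $0<x_T\le x_t\le x_0=J\le\min(I,G)$ for $t\le T$. Then $a_t\le\sqrt{NG}\le b_0/2$, so $b_t\le\frac32b_{t-1}$. By (12) and Bernoulli's inequality,
$$
\frac{x_{t-1}}{x_t}\ge1+\frac{a_t}{3Nb_t}\ge1+\frac{2}{9N}\,\frac{a_t}{b_{t-1}}\ge\Big(\frac{b_t}{b_{t-1}}\Big)^{2/(9N)} .
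$$
Multiplying over $t\le T$ gives $b_T^2\le b_0^2(x_0/x_T)^{9N}$. Also $a_t\ge x_T/(3b_T)$ for $t\le T$, so
$$
Nx_0\ge\sum_{t\le T}a_t^2\ge\frac{Tx_T^2}{9b_T^2}.
$$
Together these give $x_T^{9N+2}\le9Nb_0^2\,x_0^{9N+1}/T$. Since $x_0\le I$, the theorem follows. ∎

## 5. Two counterexamples

### Proof of Theorem 4

We construct densities with a hole that moves to ever smaller atoms. The hole deepens fast enough that its contribution to $D(W\|P_n)$ does not vanish.

**Construction.** On $\{1,2,3\}$ let $\nu=(\frac14,\frac14,\frac12)$, $\xi=(-1,1,0)$ and $\zeta=(-1,-1,1)$. Then $\nu(\xi)=\nu(\zeta)=\nu(\xi\zeta)=0$. For $k\ge0$ put
$$
\tau_k=2^{(k+2)^2},\qquad\theta_k=k+1,\qquad\ell_k=\tfrac12\log\cosh\tau_k>\theta_k,
$$
$$
U_k=\log(1+\xi\tanh\tau_k)=\tau_k\xi-2\ell_k|\xi|,\qquad V_k=\log(1+\zeta\tanh\theta_k)=\theta_k\zeta-\log\cosh\theta_k .
$$
Direct computation gives
$$
\nu(\xi U_k)=\tau_k/2,\qquad\nu(\zeta U_k)=\ell_k,\qquad\nu(\xi V_k)=0,\qquad\nu(\zeta V_k)=\theta_k. \tag{13}
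$$
Define positive weights $w_n$ by setting $\beta_n=\frac12w_n\tau_n\tanh\tau_n$ and requiring
$$
\beta_n=w_{n-1}(\ell_{n-1}-\theta_{n-1})\tanh\theta_{n-1}\qquad(n\ge1). \tag{14}
$$
Since $\ell_k=\tau_k/2+O(1)$, we have $\beta_n/\beta_{n-1}=1+O(e^{-2n})$. So $\beta_n$ has a positive finite limit, and $w_n\asymp1/\tau_n$. Normalize so that $\sum_nw_n=1$.

Let $\Omega=\{0,1,\dots\}\times\{1,2,3\}$, and let $W$ equal $w_k\nu$ on the block $\{k\}\times\{1,2,3\}$. Let $h_n$ equal $U_n$ on block $n$, $V_{n-1}$ on block $n-1$ (if $n\ge1$), and $0$ elsewhere. Define probability measures $P_n=e^{h_n}W$, and put
$$
R=P_0,\qquad d_n=h_n-h_{n-1},
$$
$$
H_1=\operatorname{span}\{1,d_1,d_3,\dots\},\qquad H_2=\operatorname{span}\{1,d_2,d_4,\dots\}.
$$

**Properties 1 and 2.** Let $n\ge1$. By (13), $\int h_k\,d(P_n-W)$ vanishes unless $k\in\{n-1,n\}$. For $k=n-1$ it equals $w_{n-1}\ell_{n-1}\tanh\theta_{n-1}$. For $k=n$ it equals $\beta_n+w_{n-1}\theta_{n-1}\tanh\theta_{n-1}$. By (14) these two values agree.

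Thus $\int d_k\,d(P_n-W)=0$ whenever $k\equiv n\pmod2$, which says that $P_n\in\mathcal Q_{i(n)}$. Since $d_n\in H_{i(n)}$, every $P\in\mathcal Q_{i(n)}$ satisfies
$$
D(P\|P_{n-1})=D(P\|P_n)+\int d_n\,dP=D(P\|P_n)+D(P_n\|P_{n-1}).
$$
So $P_n$ is the information projection of $P_{n-1}$ onto $\mathcal Q_{i(n)}$. It agrees with $W$ outside blocks $n-1$ and $n$, so $P_n\to W$.

**Property 3.** Put $y_0=1$ and $y_k=1-y_{k-1}\theta_{k-1}/\ell_{k-1}\in[0,1]$. Let $\sigma$ be the signed measure equal to $(y_k/\ell_k)\zeta\nu$ on block $k$. It has total mass zero. Its density with respect to $W$ is bounded, because $w_k\ell_k\asymp1$.

By (13), $\int h_k\,d\sigma=1$ for every $k\ge0$, so $\sigma$ annihilates $H_1$ and $H_2$. For small $\epsilon>0$ we therefore have $W+\epsilon\sigma\in\mathcal Q_1\cap\mathcal Q_2$, and
$$
D(W+\epsilon\sigma\|R)=D(W+\epsilon\sigma\|W)-\int h_0\,d(W+\epsilon\sigma)=D(W\|R)-\epsilon+O(\epsilon^2).
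$$

**Property 4.** Let $z_k$ equal $U_k$ on block $k$ and $0$ elsewhere. In $L^2(W)$ the $z_k$ are orthogonal, $\|z_k\|^2\asymp\tau_k$, and $\|d_k-z_k\|^2=O(\tau_{k-1})$. Since $\sum_k\tau_{k-1}/\tau_k<\infty$, the operator $\ell^2\to L^2(W)$ sending the $k$-th basis vector to $d_k/\|z_k\|$ is an isometry plus a Hilbert–Schmidt operator. It therefore has closed range.

The sum of this range and the constants is a closed subspace. It contains $H_1$ and $H_2$ and is contained in $\overline H_1+\overline H_2$, so it equals $\overline H_1+\overline H_2$. ∎

### Absolute continuity is not enough

**Proposition 7.** *There is a two-marginal problem in which $\mathcal Q\neq\emptyset$ and every $P\in\mathcal Q$ satisfies $P\ll R$, but the IPFP does not converge in total variation.*

*Proof.* Let $\Omega=\mathbb T\times\{0,1\}$ and let $\vartheta$ be irrational. For $(x,b)\in\Omega$, require both $x$ and $x+b\vartheta$ to be uniform. If $P$ is feasible, then $P(b=1\mid x)$ is invariant under rotation by $\vartheta$, hence constant. So $\mathcal Q$ consists of the measures $\Pi_s=\mathrm{Leb}\otimes\mathrm{Bernoulli}(s)$.

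Let $L^0(\mathbb T)$ be the complete metric space of measurable functions under convergence in measure. For $f\in L^0(\mathbb T)$ put
$$
R_f(dx,b)=\frac{e^{bf(x)}}{1+e^{f(x)}}\,dx .
$$
Each IPFP step replaces the density $p>0$ with respect to $\Pi_{1/2}$ by $2p/(p+p\circ\iota)$. Here $\iota$ is the measure-preserving involution that exchanges the two points of each fibre of the fitted variable. Therefore $u_n(f)=P_n(b=1)$ is continuous in $f$.

For bounded $f$, the minimizer is $\Pi_s$ with $\log\frac s{1-s}=\int f$, and $u_n(f)\to s$ by Theorem 1. The bounded functions with $\int f>1$ are dense in $L^0$, and so are those with $\int f<-1$. Hence for every $m$ the open sets
$$
\bigcup_{n\ge m}\{u_n>2/3\}\qquad\text{and}\qquad\bigcup_{n\ge m}\{u_n<1/3\}
$$
are dense. By Baire's theorem some $f$ lies in all of them. For $R=R_f$ the IPFP does not converge. ∎

## 6. Proof of Theorem 5

After rescaling we may assume $|Z|\le1$. Write $\bar{\mathbb E}$ for expectation under $\bar P$. For $\mathcal F_1$-measurable $q$ we have $\kappa|q|^2\le|q|\,\bar{\mathbb E}[|q\cdot Z|\mid\mathcal F_1]$. Since $Z$ is conditionally centred, this gives
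$$
|q|\le\frac2\kappa\,\bar{\mathbb E}\big[(q\cdot Z)^+\mid\mathcal F_1\big]. \tag{15}
$$

**The projection step.** Let $i(k)=1$, and assume inductively that $D(\bar P\|P_{k-1})<\infty$. Define $d_k\in L^1(\mu_1)$ as before and let $P'=e^{d_k}P_{k-1}$. Then $\bar P\ll P'$, and the two measures agree on $\mathcal F_1$. So, $\mu_1$-a.s., the conditional law of $Z$ under $\bar P$ is absolutely continuous with respect to its conditional law under $P'$.

The former law is centred and nondegenerate. Hence $q\mapsto\log\mathbb E_{P'}[e^{q\cdot Z}|\mathcal F_1]$ is strictly convex and coercive. Let $q_k$ be its unique minimizer, which is $\mathcal F_1$-measurable, and let $-v_k\le0$ be its minimum. Then
$$
P_k=e^{d_k+v_k+q_k\cdot Z}P_{k-1}
$$
satisfies the strengthened constraint.

The negative part of $\log(d\bar P/dP_k)$ is $\bar P$-integrable, so $Y=v_k+q_k\cdot Z$ has $Y^+\in L^1(\bar P)$. Now $0\le v_k\le\bar{\mathbb E}[Y^+|\mathcal F_1]$ and $(q_k\cdot Z)^+\le Y^+$. With (15), this shows that $v_k,|q_k|\in L^1(\mu_1)$.

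Thus $\log(dP_k/dP_{k-1})$ has the same finite integral $\delta_k=\int(d_k+v_k)\,d\mu_1$ under every measure satisfying the strengthened constraint. It follows that $P_k$ is the information projection and that (1) holds. In particular $S<\infty$.

**The envelope.** Include the $v_k$ in $\varphi_n^1$. Since $v_k\ge0$, we still have $\sum_i\|(\varphi_n^i)^-\|_2\le\sqrt2A_t$ for $n=tN$. Now
$$
\log p_n=\sum_i\varphi_n^i+Q_n\cdot Z,\qquad Q_n=\sum_{k\le n,\ i(k)=1}q_k .
$$
Lemma 6 therefore holds with the extra term $\int Q_n\cdot Z\,dM_t$ on the right of (4).

Take $k\in B_t$ with $i(k)=1$. We have $\int Q_n\cdot Z\,dP_k=0$ and $M_t\le P_k$. So by (15) the extra term is at most
$$
\int|Q_n|(1-\rho_1)\,d\mu_1\le\frac2\kappa\int(Q_n\cdot Z)^+(1-\rho_1)\,d\bar P .
$$
With $\bar p=d\bar P/dR$, we have $\bar P$-a.s.
$$
(Q_n\cdot Z)^+\le\log^+\bar p+\log^+(p_n/\bar p)+\sum_i(\varphi_n^i)^- .
$$
The middle term has $L^2(\bar P)$ norm at most $1$, because $(\log^+x)^2\le x$. The extra term is thus at most
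$$
\frac2\kappa\Big(\int(1-\rho_1)\log^+\bar p\;d\bar P+2a_t\big(1+\sqrt2A_t\big)\Big).
$$
This tends to $0$ along the subsequence given by (5), by (3) and dominated convergence.

Finally, the weak limit of $M_t$ satisfies the conditional moment constraint, since $Z$ is bounded and the mass of $P_k-M_t$ tends to $0$. The rest of the proof of Theorem 1 applies unchanged. ∎
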